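\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\scl}{\mathrm{sc}}

\begin{document}
\title[Densities of algebraic Bernoulli convolutions]{Algebraic Bernoulli convolutions without exact overlaps are in $L^q$ for all finite $q$, and $\mu_{3/2}$ is continuous}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{28A80, 42A85, 11J87}
\keywords{Bernoulli convolution, continuous density, subspace theorem, inverse theorem}

\begin{abstract}
Let $\lambda\in(1,2)$ be an algebraic number which is not a root of a nonzero polynomial with coefficients $0,\pm1$. We prove that the Bernoulli convolution $\mu_\lambda$ has a density in $L^q$ for every finite $q$. The density is continuous when $\lambda$ is below an explicit threshold between $\sqrt2$ and $\pi/2$. It is continuous for every rational $\lambda\le 1.57$, including $\lambda=3/2$.
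\end{abstract}

\maketitle

\section{Introduction}
For $\lambda\in(1,2)$, the Bernoulli convolution $\mu_\lambda$ is the law of
\[
S_\lambda=\sum_{j\ge0}\pm\lambda^{-j},
\]
where the signs are independent and fair. One would like to know, for each given $\lambda$, whether $\mu_\lambda$ has a density, to which $L^q$ spaces the density belongs, and whether it is continuous. In the last case we call $\mu_\lambda$ \emph{continuous}, as in \cite{Yu}. We say that $\lambda$ has \emph{exact overlaps} if it is a root of a nonzero polynomial with coefficients $0,\pm1$. The main results in the literature are the following.

\subsection*{Dimension and singularity}
\begin{itemize}
\item \cite{H}, \cite{V2}: If there are no exact overlaps, then $\mu_\lambda$ has dimension one. For algebraic $\lambda$ it then has every Frostman exponent below one \cite{Sh}.
\item \cite{E39}, \cite{OA}: Pisot numbers give singular measures. By a recent preprint, so do the quartic Salem numbers. All these parameters have exact overlaps.
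\end{itemize}

\subsection*{Densities for explicit parameters}
\begin{itemize}
\item \cite{G}, \cite{Yu}: For Garsia numbers, that is, algebraic integers of Mahler measure $2$ with all conjugates outside the unit circle, the density is bounded. Yu proved that it is H\"older continuous if also $\lambda\le\sqrt2$. His proof applies to any algebraic $\lambda\le\sqrt2$ with no exact overlaps and with power Fourier decay. For Garsia numbers this decay comes from \cite{DFW}.
\item \cite{V1}, \cite{K}, \cite{KK1}: There is a density if $\lambda$ is algebraic and close enough to $1$ in terms of its Mahler measure, and for certain $\lambda$ of Mahler measure close to $2$.
\item \cite{KK2}: Whenever there is a density, it is in $L^q$ for some $q>1$. It is continuous if $\lambda$ is algebraic and close enough to $1$ in terms of its degree and Mahler measure. This covers $\lambda=n/(n-1)$ for $n\ge588$.
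\end{itemize}

\subsection*{Generic results}
\cite{So}, \cite{Sh14}, \cite{Sh}: Outside a set of parameters of Hausdorff dimension zero, the density exists, lies in $L^q$ for all finite $q$, and is continuous if $\lambda<\sqrt2$.
\medskip

The $L^q$ and continuity results of Shmerkin and Yu rely on power Fourier decay, which is not known for any rational $\lambda\in(1,2)$. Their continuity results also stop at $\sqrt2$, because they split $\mu_\lambda$ into two factors of full dimension and apply the Cauchy--Schwarz inequality. We remove the first restriction and go past the second.

\begin{thm}\label{thm:rat}
Let $\lambda\in(1,2)$ be rational. Then $\mu_\lambda$ has a density in $L^q$ for every $q\in[1,\infty)$. If $\lambda\le1.57$, then $\hat\mu_\lambda\in L^1$, and so $\mu_\lambda$ is continuous.
\end{thm}

Thus $\mu_{n/(n-1)}$ is continuous for every $n\ge3$. For algebraic $\lambda$, let $H(\lambda)$ be the least $H$ such that $\lambda$ is a root of a nonzero integer polynomial with coefficients in $[-H,H]$. Having no exact overlaps means $H(\lambda)\ge2$.

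\begin{thm}\label{thm:main}
Let $\lambda\in(1,2)$ be algebraic with $H=H(\lambda)\ge2$.
\begin{enumerate}
\item[(i)] The measure $\mu_\lambda$ has a density in $L^q$ for every $q\in[1,\infty)$.
\item[(ii)] If $\lambda<H\sin\frac{\pi}{2H}$, then $\hat\mu_\lambda\in L^1$, and so $\mu_\lambda$ is continuous.
\end{enumerate}
\end{thm}

By (i), an algebraic number can be an exception to Shmerkin's generic $L^q$ theorem only if it has exact overlaps. The threshold in (ii) is $\sqrt2$ for $H=2$, and it increases to $\pi/2$ as $H\to\infty$. We do not obtain continuity on the whole of $(1,2)$; see Section \ref{sec:q}.

Continuity comes from a criterion for the integrability of $\hat\mu_\lambda$. For a $1$-periodic trigonometric polynomial $u$, put
\[
\M_n(u)=\lim_{X\to\infty}\frac1{X}\int_0^X\prod_{j=0}^{n-1}u(\lambda^j\xi)\,d\xi
=\sum_{\substack{q\in\Z^n\\ \sum q_j\lambda^j=0}}\hat u(q_0)\cdots\hat u(q_{n-1}).
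\]

\begin{thm}\label{thm:crit}
Let $\lambda\in(1,2)$ be algebraic without exact overlaps, and let $p>0$. Suppose that a trigonometric polynomial $u$ satisfies $u(x)>|\cos\pi x|^p$ for all $x$, and $\M_n(u)=O(\lambda^{-n})$. Then $\int|\hat\mu_\lambda|^p<\infty$.
\end{thm}

The number $\pi/2$ appears because $|\cos\pi x|$ has mean $2/\pi$.

\begin{rem}\upshape
The proof has two main steps. The first, Proposition \ref{prop:mean}, passes from mean values over the whole line to bounds on every interval of length $\lambda^n$, at a loss of $e^{o(n)}$. It is a frequency-side relative of the slicing theorems in \cite{Sh}, and it uses the inverse theorem of that paper.

Without power decay we cannot afford this loss, since a frequency of size $\lambda^n$ may have $|\hat\mu_\lambda|\approx e^{-k}$ with $k$ far smaller than $n$. The second step, Proposition \ref{prop:structure}, shows that such frequencies essentially branch only on a few long ranges of scales, of total length $O(k)$. This reduces the loss to $e^{o(k)}$, both in Proposition \ref{prop:mean} and in Shmerkin's Frostman estimate.

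Coding a frequency by the nearest integers to its orbit goes back to Pisot, Erd\H{o}s and Kahane, and gives logarithmic Fourier decay \cite{BS}. We combine it with the subspace theorem, in the manner of the work of Corvaja and Zannier on lacunary series \cite{CZ}. Nguyen \cite{N} has applied Roth's theorem to a different problem on $\hat\mu_\lambda$. Our bounds are ineffective.
\end{rem}

\section{Preliminaries}
\subsection{Notation}
From now on $\lambda\in(1,2)$ is algebraic of degree $d$ and has no exact overlaps. Its minimal polynomial over $\Z$ is $P(x)=\sum p_tx^t$. We work with the law $\mu$ of $S_\lambda/2$, so that
\[
\hat\mu(\xi)=\int e^{-2\pi i\xi x}d\mu(x)=\prod_{j\ge0}\cos(\pi\xi\lambda^{-j}).
\]
Logarithms are natural, $\|x\|$ is the distance from $x$ to $\Z$, and $x^+=\max\{x,0\}$. Constants $C$ and implied constants may depend on $\lambda$. Intervals are half-open, and intervals of indices consist of integers. An \emph{$n$-block} is an interval of indices $[in,(i+1)n)$ with $i\ge0$ an integer.

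\subsection{Energy and scales}
For $J\subset\Z$ and an integer $k\ge1$, put
\[
E_J(\xi)=\sum_{j\in J}\|\xi\lambda^{-j}\|^2,\qquad E=E_{[0,\infty)},\qquad \Omega_k=\{\xi\in\R:E(\xi)\le k\}.
\]
We call $E_J(\xi)$ the \emph{energy} of $\xi$ on $J$. We have
\begin{equation}\label{eq:energy}
|\hat\mu(\xi)|\le e^{-E(\xi)},\qquad E_J(\xi\pm\xi')\le2E_J(\xi)+2E_J(\xi').
\end{equation}
The set of \emph{scales} of $B\subset\R$ is
\[
\scl(B)=\{j\ge0:\lambda^j\le|\xi-\xi'|<\lambda^{j+1}\text{ for some }\xi,\xi'\in B\}.
\]
For $J=[j,j')$ with $j\geq 0$, let $b_B(J)$ be the largest cardinality of a subset of $B$ whose nonzero distances all lie in $[\lambda^j,\lambda^{j'})$. If $J$ misses $\scl(B)$, then $b_B(J)\le1$.

We will often cut an interval of length $\lambda^{j'}$ into consecutive \emph{cells} of length $\lambda^j$, the last one possibly shorter. At most $2b_B(J)$ of the cells meet $B$, as one sees by treating the even and odd cells separately.

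\subsection{Two theorems of Shmerkin}
By \cite[Theorem 1.5]{Sh}, which applies to algebraic parameters without exact overlaps, for each $\epsilon>0$ we have
\begin{equation}\label{eq:frostman}
\mu([x,x+r])\ll_\epsilon r^{1-\epsilon}\qquad(x\in\R,\ 0<r\le1).
\end{equation}
We also need the following part of the inverse theorem \cite[Theorem 2.1]{Sh}, rescaled to the integers. For the version on the line, see \cite[Theorem 2.2]{RS}.

\begin{thm}[Shmerkin]\label{thm:inverse}
Given $\gamma>0$ and $D_0$, there are an integer $D\ge D_0$ and $\epsilon>0$ such that the following holds for all large $r$. Let $A$ be a nonempty subset of $\Z\cap[0,2^{rD})$, and let $\nu$ be a probability measure on $\Z\cap[0,2^{rD})$ with
\[
\|1_A*\nu\|_{\ell^2}\ge2^{-\epsilon rD}\|1_A\|_{\ell^2}.
\]
Then there are $B\subset\operatorname{supp}\nu$ and $\mathcal S\subset[0,r)$ with
\[
\nu(B)\ge2^{-\gamma rD},\qquad \#A\ge2^{(1-\gamma)D\#\mathcal S},
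\]
such that for $i\in[0,r)\setminus\mathcal S$, the part of $B$ in any interval of length $2^{(i+1)D}$ can be covered by two intervals of length $2^{iD}$.
\end{thm}

\subsection{Sums of $S$-integers}
Normalize the absolute values $|\cdot|_v$ of $\mathbb Q(\lambda)$ so that the product formula holds and real places carry the usual absolute value. Let $v_0$ be the place given by $\mathbb Q(\lambda)\subset\R$.

There is a place $v_1\ne v_0$ with $|\lambda|_{v_1}>1$. Otherwise $\lambda$ would be an algebraic integer with all other conjugates in the closed unit disc. Under the Minkowski embedding, the $2^n$ sums $\sum_{j<n}\omega_j\lambda^j$ with $\omega_j\in\{0,1\}$ would then lie among $O(\lambda^nn^{d-1})$ lattice points. Two of them would coincide, giving an exact overlap.

The next result is a consequence of the subspace theorem. See \cite[Theorem 2]{Ev} and \cite[Chapter 6]{EG}.

\begin{thm}[Evertse]\label{thm:evertse}
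Let $S$ be a finite set of places containing $v_1$ and the archimedean places. Let $r\ge0$ and $\epsilon>0$. For all $S$-integers $x_0,\dots,x_r$ with no vanishing nonempty subsum,
\[
|x_0+\dots+x_r|_{v_1}\prod_{i=0}^r\prod_{v\in S}|x_i|_v\gg_{S,r,\epsilon}\max_i|x_i|_{v_1}\Big(\prod_{v\in S}\max_i|x_i|_v\Big)^{-\epsilon}.
\]
\end{thm}

\subsection{Trigonometric majorants}
If $u$ has degree less than $H(\lambda)$, only $q=0$ contributes to $\M_n(u)$, so
\begin{equation}\label{eq:lowdeg}
\M_n(u)=\hat u(0)^n.
\end{equation}
We use the classical construction of one-sided approximations by Hermite interpolation.

\begin{lma}\label{lma:major}
For $H\ge2$ there is an even trigonometric polynomial $u_H\ge|\cos\pi x|$ of degree less than $H$, with equality at the points $x_i=\frac12+\frac{2i+1}{2H}$, $0\le i<H$. Its mean is $(H\sin\frac\pi{2H})^{-1}$.
\end{lma}
\begin{proof}
The numbers $t_i=\cos^2\pi x_i\in(0,1]$ come in equal pairs, apart from a single $t_i=1$ when $H$ is odd. Let $Q$ be the polynomial of degree less than $H$ that interpolates $\sqrt t$ at the $t_i$, with multiplicity. The $H$-th derivative of $\sqrt t$ has sign $(-1)^{H-1}$, and $(-1)^H\prod(t-t_i)\ge0$ on $[0,1]$. The remainder formula therefore gives $Q(t)\ge\sqrt t$ on $[0,1]$. Take $u_H(x)=Q(\cos^2\pi x)$. Its mean equals its average over the $x_i$, which is $\frac1H\sum_i\sin\frac{(2i+1)\pi}{2H}=(H\sin\frac\pi{2H})^{-1}$.
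\end{proof}

\section{Proofs of the results}

\subsection{From mean values to all intervals}
A \emph{weight of length $\ell$} is a Lipschitz function $w:(\R/\Z)^\ell\to(0,1]$. We call it \emph{subcritical} if $w(x)\le\prod_ju(x_j)$ for some positive trigonometric polynomial $u$ with $\M_n(u)=O(\lambda^{-n})$. In this subsection $n,m,N$ are multiples of $\ell$, and constants may depend on $w$ and $u$. Put
\[
W_n(\xi)=\prod_{\ell\text{-blocks }I\subset[0,n)}w\big((\xi\lambda^{-j})_{j\in I}\big),
\]
\[
Z_n(y)=\sum_{s\in\Z\cap[0,\lambda^n)}W_n(y+s),\qquad \bar Z_n=\sup_{y\in\R}Z_n(y),\qquad
|\xi|_n=\max_{0\le j<n}\|\xi\lambda^{-j}\|.
\]
Since $\log w$ is Lipschitz,
\begin{equation}\label{eq:dist}
W_n(\xi)\ll W_n(\xi')\quad\text{if }|\xi-\xi'|\le1\text{ or }|\xi-\xi'|_n\le2/n.
\end{equation}
We have $W_{n+m}(\xi)=W_n(\xi\lambda^{-m})W_m(\xi)$. Cutting into cells of length $\lambda^m$ and using \eqref{eq:dist}, we obtain
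\begin{equation}\label{eq:rec}
Z_{n+m}(\lambda^my)\ll\sum_{0\le s<\lambda^n}W_n(y+s)\,Z_m(\lambda^m(y+s))\le Z_n(y)\bar Z_m.
\end{equation}

\begin{lma}\label{lma:tree}
Let $w$ be a weight of length $\ell$. Let $\mathcal J$ be a partition of $[0,n)$ into intervals whose lengths are multiples of $\ell$. Let $\sigma$ be Lebesgue measure, or counting measure on a coset of $\Z$. If the Borel set $B$ lies in an interval of length $\lambda^n$, then
\[
\int_BW_n\,d\sigma\le\prod_{J\in\mathcal J}C\min\{\bar Z_{\#J},\,b_B(J)\}.
\]
\end{lma}
\begin{proof}
Let $\Sigma_j$ be the supremum of $\int_{B\cap I}W_j\,d\sigma$ over intervals $I$ of length $\lambda^j$. Then $\Sigma_0\le1$. Let $J=[j,j')\in\mathcal J$, and cut $[x,x+\lambda^{j'})$ into cells of length $\lambda^j$, numbered by $0\le s<\lambda^{j'-j}$. On cell $s$ we have $W_{j'}(\xi)\ll W_{j'-j}(x\lambda^{-j}+s)W_j(\xi)$. Summing over the cells that meet $B$ gives $\Sigma_{j'}\ll\min\{\bar Z_{\#J},b_B(J)\}\Sigma_j$.
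\end{proof}

\begin{prop}\label{prop:mean}
If $w$ is subcritical, then $\bar Z_n\le e^{o(n)}$.
\end{prop}
\begin{proof}
By \eqref{eq:rec} the limit $\theta=\lim\frac1n\log\bar Z_n$ exists. Suppose that $\theta>0$. We will construct a set that is too small to satisfy Theorem \ref{thm:inverse}.

\emph{Step 1: long intervals.} The frequencies of $\prod_{j<m}u(\xi\lambda^{-j})$ are values at $1/\lambda$ of integer polynomials of degree less than $m$ with bounded coefficients. By Liouville's inequality there is an integer $\kappa\ge1$ such that the nonzero ones exceed $\lambda^{-\kappa m}$ in modulus. Fix a Schwartz function $\varphi\ge1_{[0,1]}$ with $\hat\varphi$ supported in $[-1,1]$. For $X\ge\lambda^{\kappa m}$,
\[
\int_x^{x+X}W_m\le\int\varphi\Big(\frac{\xi-x}X\Big)\prod_{j<m}u(\xi\lambda^{-j})\,d\xi=X\hat\varphi(0)\M_m(u)\ll X\lambda^{-m}.
\]
Since $Z_m(y)\ll\int_y^{y+2\lambda^m}W_m$, it follows that
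\begin{equation}\label{eq:long}
\sum_{0\le s<2\lambda^n}Z_m(\lambda^m(x+s))\ll\lambda^n\qquad(x\in\R,\ n\ge\kappa m).
\end{equation}

\emph{Step 2: an extremal family.} An \emph{$n$-ball} is a closed ball for the pseudometric $|\xi-\xi'|_n$. Let $r_0=(2\sum|p_t|)^{-1}$. Call a set \emph{$n$-separated} if its points are more than $r_0$ apart in this pseudometric. Such a set has at most $C^n$ points.

If $|\xi|_n\le r_0$, the signed distances $\epsilon_j$ from $\xi\lambda^{-j}$ to $\Z$ satisfy $\sum_tp_t\epsilon_{j-t}=0$ for $d\le j<n$, because this sum is an integer of modulus at most $1/2$. So $(\epsilon_j)_{j<n}$ lies in a fixed subspace of $\R^n$ of dimension at most $d$. Hence an $n$-ball of radius $r_0$ can be covered by $O(n^d)$ $n$-balls of radius $1/n$.

Let $\mathcal N_n(\eta)$ be the largest size of an $n$-separated subset of $\{Z_n\ge e^{(\theta-\eta)n}\}$, and put
\[
\beta=\lim_{\eta\downarrow0}\limsup_{n\to\infty}\frac1n\log\mathcal N_n(\eta)\in[0,\infty).
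\]
This definition and the covering bound give the following, along any sequence $n\to\infty$.
\begin{itemize}
\item[$(*)$] A set on which $Z_n\ge e^{\theta n-o(n)}$ can be covered by $e^{\beta n+o(n)}$ $n$-balls of radius $1/n$.
\end{itemize}
Also, along some sequence $N\to\infty$ there are $N$-separated sets of size at least $e^{\beta N-o(N)}$ on which $Z_N\ge e^{\theta N-o(N)}$. We work along this sequence, and write $a\lesssim b$ for $a\le e^{o(N)}b$. Split $N=n+m$ with $\kappa m\le n\le\kappa m+O(1)$, and write the separated set as $\lambda^mY$.

\emph{Step 3: an almost invariant set.} By \eqref{eq:rec}, $Z_n\gtrsim e^{\theta n}$ on $Y$. By $(*)$, some $n$-ball of radius $1/n$ contains a set $Y'\subset Y$ with $\#Y'\gtrsim e^{\beta m}$. Since $|\lambda^m\xi|_N=\max\{|\xi|_n,|\lambda^m\xi|_m\}$, the set $\lambda^mY'$ is $m$-separated. Fix $y_0\in Y'$ and put
\[
\nu(s)=\frac{W_n(y_0+s)}{Z_n(y_0)}\quad(0\le s<\lambda^n),\qquad z(y)=Z_m(\lambda^my),
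\]
\[
U=\{y\in\R:|\lambda^m(y-y')|_m\le1/m\text{ for some }y'\in Y'\}.
\]
By \eqref{eq:rec} and \eqref{eq:dist}, $\sum_s\nu(s)z(y+s)\gtrsim e^{\theta m}$ for $y\in Y'$, and hence for $y\in U$. Let $2\tau$ be the infimum of this sum over $U$, and let $V=\{z\ge\tau\}$. Then $\tau\gtrsim e^{\theta m}$ and
\begin{equation}\label{eq:UV}
\sum_s\nu(s)1_V(y+s)\ge\tau/\bar Z_m\gtrsim1\qquad(y\in U).
\end{equation}

The set $\lambda^mU$ is a disjoint union of $\gtrsim e^{\beta m}$ $m$-balls of radius $1/m$. By $(*)$, the set $\lambda^mV$ is covered by $\lesssim e^{\beta m}$ such balls. These balls are translates of one another. They have a positive asymptotic density in $\R$, because a linear flow on a torus equidistributes in its closure. So the upper density of $V$ is $\lesssim$ the density of $U$. Averaging over $x$, we find $x\in\R$ for which the sets of integers
\[
A'=\{0\le s<\lambda^n:x+s\in U\},\qquad A=\{0\le s<2\lambda^n:x+s\in V\}
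\]
satisfy $A'\ne\emptyset$ and $\#A\lesssim\#A'$. By \eqref{eq:UV}, $A\neq\emptyset$ and $1_{-A}*\nu\gtrsim1$ on $-A'$. Therefore
\begin{equation}\label{eq:noflat}
\|1_{-A}*\nu\|_{\ell^2}\gtrsim\|1_{-A}\|_{\ell^2}.
\end{equation}
On the other hand, \eqref{eq:long} gives $\tau\#A\ll\lambda^n$. So for large $N$ we have $\#A\le\lambda^{(1-3c)n}$, where $c\in(0,1/3)$ depends only on $\theta,\kappa,\lambda$.

\emph{Step 4: the contradiction.} Fix $0<\gamma<\min\{c,c\theta/3\}$ and a large $D_0$, and take $D$ from Theorem \ref{thm:inverse}. Let $r$ be least with $2^{rD}>2\lambda^n$. By \eqref{eq:noflat}, for large $N$ the theorem applies to $\nu$ and a translate of $-A$. It yields $B$ and $\mathcal S$, and the bound on $\#A$ forces $\#\mathcal S\le(1-2c)r$.

For $i\le r-2$, let $j_i$ be the largest multiple of $\ell$ with $\lambda^{j_i}\le2^{iD}$, and let $j_{r-1}=n$. The intervals $J_i=[j_i,j_{i+1})$ partition $[0,n)$. They have length $D\log_\lambda2+O(1)$, except that the last may be up to about twice as long. If $i\le r-3$ and $i\notin\mathcal S$, then $b_B(J_i)=O(1)$, uniformly in $D$. If $D_0$ and $N$ are large, the other intervals have total length at most $(1-c)n$, and each satisfies $\bar Z_{\#J_i}\le e^{(\theta+\gamma)\#J_i}$. Moreover $r$ constant factors contribute at most $e^{\gamma n}$. Lemma \ref{lma:tree}, applied to $y_0+B$, now gives
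\[
\lambda^{-\gamma n}e^{\theta n}\lesssim\nu(B)Z_n(y_0)\le e^{\gamma n+(\theta+\gamma)(1-c)n}.
\]
Hence $c\theta\le3\gamma$, contrary to the choice of $\gamma$.
\end{proof}

\subsection{Frequencies of small energy branch at few scales}

\begin{lma}\label{lma:window}
There is an integer $R\ge2$ with the following property. For every $D>0$ there is $L$ such that, for all integers $j$ and $n\ge L$,
\[
\lambda^{j+n}\le|\xi|\le\lambda^{j+2n}\quad\Longrightarrow\quad E_{[j-Rn,j)}(\xi)>D.
\]
\end{lma}
\begin{proof}
Choose $R$ with $|\lambda|_{v_1}^R\ge\lambda^4$. By rescaling we may take $j=0$. Put $N=Rn$ and suppose that $\sum_{i=1}^N\|\xi\lambda^i\|^2\le D$.

Write $P(x)=(x-\lambda)\sum_{t<d}\beta_tx^t$. Fix $S$ as in Theorem \ref{thm:evertse}, large enough that $\lambda$ is an $S$-unit and the $\beta_t$ are $S$-integers. Let $m_i$ be a nearest integer to $\xi\lambda^i$, and put
\[
c_i=\sum_tp_tm_{i+t},\qquad y_i=\sum_t\beta_tm_{i+t}.
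\]
Then $y_{i+1}=\lambda y_i+c_i$, so
\begin{equation}\label{eq:sum}
\lambda^{-N}y_N=y_0+\sum_{0\le i<N}c_i\lambda^{-i-1}.
\end{equation}
The $c_i$ are integers with $|c_i|\ll\max_{0\le t\le d}\|\xi\lambda^{i+t}\|$. So they are bounded, and only $O(D+1)$ of those in \eqref{eq:sum} are nonzero.

In $\R$ we have $y_0=P'(\lambda)\xi+O(1)$. At every $v\in S\setminus\{v_0\}$ we have $|y_i|_v\ll1$. This is clear for finite $v$. For an embedding $\iota$ with $\iota(\lambda)\ne\lambda$, it holds because $\sum_t\iota(\beta_t)\lambda^t=P(\lambda)/(\lambda-\iota(\lambda))=0$.

For large $n$, no subsum on the right of \eqref{eq:sum} that contains $y_0$ can vanish, since $|y_0|\gg\lambda^n$ and the other terms have total modulus $O(1)$. Discard a maximal vanishing subsum, and apply Theorem \ref{thm:evertse} to the remaining terms. We have $\prod_{v\in S}|c_i\lambda^{-i-1}|_v\ll1$ and $\prod_{v\in S}|y_0|_v\ll\lambda^{2n}|y_0|_{v_1}$. Thus
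\[
|\lambda|_{v_1}^{-N}\lambda^{2n}|y_0|_{v_1}\gg_{D,\epsilon}|y_0|_{v_1}C^{-\epsilon N}.
\]
Choose $\epsilon$ with $C^{\epsilon R}\le\lambda$. Then $\lambda^{-2n}\gg_D\lambda^{-n}$, which bounds $n$.
\end{proof}

Suppose that $\lambda^M\le|\xi|<\lambda^{M+1}$ with $M\geq L$. Applying the lemma with $n=L(R+1)^i$ and $j=M-n$ gives disjoint intervals of energy greater than $D$. So $E(\xi)\ge D\lfloor\log_{R+1}(M/L)\rfloor$. Since $D$ is arbitrary, $\Omega_k$ is compact, and we can fix powers of two $N_k\ge k$ with
\begin{equation}\label{eq:Nk}
\operatorname{diam}\Omega_k<\lambda^{N_k},\qquad\log N_k=o(k).
\end{equation}

\begin{lma}\label{lma:CZ}
For every $\alpha>0$ there is a power of two $L$ such that the following holds for large $k$. The set $\Omega_k$ has a partition into at most $e^{\alpha k}$ Borel sets $B$, for each of which $\scl(B)$ is covered by at most $\alpha k$ $L$-blocks in $[0,N_k)$.
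\end{lma}
\begin{proof}
Let $D$ be large, and take $L$ from Lemma \ref{lma:window}, increased to a power of two. Put $R'=(R+1)(R+2)$. Consider the $n$-blocks $I=[a,a+n)\subset[0,N_k)$, where $n\ge L$ runs over powers of two. Attach to $I$ the two windows
\[
I_1=[a-(R+1)n,\,a-n),\qquad I_2=[a-R'n,\,a-(R+2)n).
\]
Given $\xi\in\Omega_k$, label $I$ by the least $t\in\{1,2\}$ with $E_{I_t}(\xi)\le D/4$. Call $I$ \emph{bad} if there is no such $t$.

Suppose that $\xi$ and $\xi'$ give $I$ the same label $t$. Then $E_{I_t}(\xi-\xi')\le D$ by \eqref{eq:energy}. Lemma \ref{lma:window}, used with $n$ or with $(R+2)n$, shows that
\begin{equation}\label{eq:label}
|\xi-\xi'|\notin[\lambda^a,\lambda^{a+n}).
\end{equation}

We count the bad blocks for a given $\xi$. By \eqref{eq:Nk}, only $o(k)$ blocks have $a<R'n$. To count the others, mark each $j\ge0$ for which $(E_{[0,j)}(\xi),E_{[0,j+1)}(\xi)]$ contains a multiple of $D/4$. There are at most $4k/D$ marks. A bad block with $a\ge R'n$ has a mark in each window. So the gaps between consecutive marks inside $[a-R'n,a)$ have total length at least $n$. For fixed $n$, a gap of length $g$ lies in at most $R'$ of the intervals $[a-R'n,a)$, and in none unless $n\ge g/R'$. The number of these bad blocks is therefore at most
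\[
\sum_{\text{gaps}}\ \sum_{n=2^i\ge g/R'}\frac{R'g}{n}\le\frac{8R'^2k}{D}.
\]
If $D$ and then $k$ are large, there are at most $\alpha k/10$ bad blocks in all.

Start from $[0,N_k)$, and keep bisecting as long as the current block is bad and longer than $L$. This gives a binary tree with at most $\alpha k/5+1$ nodes. Each node is internal, a leaf labelled $1$, a leaf labelled $2$, or a bad leaf of length $L$. The list of these types in depth-first order determines the labelled tree. So there are at most $4^{\alpha k/5+2}\le e^{\alpha k}$ labelled trees, and we partition $\Omega_k$ accordingly. By \eqref{eq:label}, the scales of each class lie in its bad leaves.
\end{proof}

\subsection{Branching requires dense energy}
Fix $\eta>0$ with $\frac12+\eta<1/\lambda$. Then fix $T,\delta>0$ such that
\[
e^{-T\|x\|^2}\le\cos^2\pi x+\eta\quad(x\in\R),\qquad e^{3T\delta}(\tfrac12+\eta)\le1/\lambda.
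\]
These constants depend only on $\lambda$. For every $\ell$, the weight
\begin{equation}\label{eq:w}
w(x_1,\dots,x_\ell)=\exp\Big(-T\Big(\sum_j\|x_j\|^2-3\delta\ell\Big)^+\Big)
\end{equation}
is subcritical: take $u=e^{3T\delta}(\cos^2\pi x+\eta)$ and use \eqref{eq:lowdeg}. Define the \emph{excess energy}
\[
X_{\ell,J}(\xi)=\sum_{\ell\text{-blocks }I\subset J}(E_I(\xi)-\delta\ell)^+,\qquad X_\ell=X_{\ell,[0,\infty)}.
\]
In the next lemma the error is small compared with $t$, however small $t$ is compared with $n$. The proof is a tensor power argument that uses sums of random dilates.

\begin{lma}\label{lma:sparse}
Given $\ell\ge1$ and $\epsilon>0$, there is $n_0(\ell,\epsilon)$ with the following property. Let $n\ge n_0$ be a multiple of $\ell$, and let $A\subset\R$ be a nonempty set whose nonzero distances lie in $[\lambda^n,\lambda^{2n})$. Suppose that
\[
E_{[0,3n)}(\xi)+\#\scl(A)\le t,\qquad X_{\ell,[0,3n)}(\xi)\le x\qquad(\xi\in A).
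\]
Then $\log\#A\le Tx+\epsilon t$.
\end{lma}
\begin{proof}
We may assume $\#A\ge2$, so that $t\ge1$. Let $F=\scl(A)\subset[n,2n)$. Let $\rho\in(0,1)$ be small and put $m=\lceil\rho n/t\rceil$. Then $m\le n$ and $(m-1)t\le\rho n\le mt$.

For $1\le i\le m$, choose a point $\xi_i\in A$, a sign $\sigma_i$ and a shift $a_i\in\ell\Z\cap[0,n)$, all uniformly and independently. Put
\[
\zeta=\sum_{i=1}^m\sigma_i\xi_i\lambda^{-a_i}.
\]
Let $W_{2n}$ and $\bar Z_{2n}$ refer to the weight \eqref{eq:w}.

\emph{The weight of $\zeta$.} Fix an $\ell$-block $I\subset[0,2n)$. Let $v_i\in\R^I$ be $\sigma_i$ times the vector of signed distances from $\xi_i\lambda^{-a_i-j}$ to $\Z$, $j\in I$. The $v_i$ are independent and symmetric. In the Euclidean norm,
\[
E_I(\zeta)\le\Big|\sum v_i\Big|^2,\qquad|v_i|^2=E_{I+a_i}(\xi_i),\qquad\EE|v_i|^2\le t\ell/n.
\]
So $Q=\sum_{i\ne i'}|v_i|^2|v_{i'}|^2$ has expectation at most $\rho mt\ell^2/n$. Write
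\[
\Big|\sum v_i\Big|^2=\max_i|v_i|^2+\Delta_1+\Delta_2,
\]
where $\Delta_1$ is the sum of the other $m-1$ terms $|v_i|^2$, and $\Delta_2=\sum_{i\ne i'}\langle v_i,v_{i'}\rangle$. Then $\Delta_1^2\le Q$ and $\EE\Delta_2^2\le2\EE Q$. Since $(\Delta-\delta\ell)^+\le\Delta^2/(4\delta\ell)$ for all real $\Delta$,
\[
\EE(E_I(\zeta)-3\delta\ell)^+\le\sum_i\EE(E_{I+a_i}(\xi_i)-\delta\ell)^++\frac{\rho mt\ell}{\delta n}.
\]
Summing over the $2n/\ell$ blocks gives
\begin{equation}\label{eq:cost}
-\EE\log W_{2n}(\zeta)\le Tm(x+2\rho t/\delta).
\end{equation}

\emph{The number of values of $\zeta$.} Fix an integer $K$ with $\sum_{h\ge1}\lambda^{1-hK}\le1/2$. Let $F_i$ be the set of $j\in F$ such that $j-a_i$ is within distance $K$ of $F-a_{i'}$ for some $i'\ne i$. Then
\begin{equation}\label{eq:conflict}
\EE\#F_i\le(2K+1)(m-1)t^2\ell/n\le(2K+1)\ell\rho t.
\end{equation}
Now fix the shifts and signs. Colour each tuple $(\xi_i)\in A^m$ by the residues $\lfloor\xi_i\lambda^{-j}\rfloor\bmod3$, for $1\le i\le m$ and $j\in F_i$. Equal residues at $j$ force a distance below $\lambda^j$ or above $2\lambda^j>\lambda^{j+1}$. So for two distinct tuples of the same colour, each nonzero $|\xi_i-\xi_i'|$ lies in $[\lambda^{j_i},\lambda^{j_i+1})$ with $j_i\in F\setminus F_i$. The integers $j_i-a_i$ are positive and more than $K$ apart. The largest term therefore dominates, and $|\zeta-\zeta'|\ge1/2$.

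All values of $\zeta$ lie in an interval of length $m\lambda^{2n}$. By \eqref{eq:dist},
\[
\sum_{(\xi_i)\in A^m}W_{2n}(\zeta)\le C_\ell\,m\,3^{\sum\#F_i}\bar Z_{2n}.
\]
Take logarithms, apply Jensen's inequality, and average over shifts and signs. This gives
\[
m\log\#A+\EE\log W_{2n}(\zeta)\le\log3\sum_i\EE\#F_i+\log(C_\ell m\bar Z_{2n}).
\]
By Proposition \ref{prop:mean}, the last term is at most $\rho^2n\le\rho mt$ once $n$ is large in terms of $\ell$ and $\rho$. With \eqref{eq:cost} and \eqref{eq:conflict} we get $\log\#A\le Tx+O_\ell(\rho t)$. It remains to take $\rho$ small.
\end{proof}

\begin{prop}\label{prop:structure}
Let $\gamma>0$ and $n_*\ge1$. For large $k$, the set $\Omega_k$ has a partition into at most $e^{\gamma k}$ Borel sets $B$ with the following property. For each $B$ there is a partition of $[0,N_k)$ into at most $\gamma k$ intervals, some of which are called heavy, such that
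\begin{enumerate}
\item[(a)] each heavy interval has length at least $n_*$, and their total length is at most $4k/\delta$;
\item[(b)] the product of $b_B(J)$ over the other intervals $J$ is at most $e^{\gamma k}$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\alpha\in(0,1/2)$ be small, and take $L$ from Lemma \ref{lma:CZ}. Put $M=\lceil1/\alpha\rceil$. Fix powers of two $\ell_0<\dots<\ell_M$ with $\ell_0\ge\max\{L,n_*\}$ and $\ell_{h+1}\ge n_0(\ell_h,\alpha/L)$. We refine each class of Lemma \ref{lma:CZ}. Let $F$ be the union of the at most $\alpha k$ $L$-blocks that cover its scales.

Let $\xi$ belong to the class. Since $y\mapsto y^+$ is subadditive,
\[
k\ge X_{\ell_0}(\xi)\ge\dots\ge X_{\ell_M}(\xi)\ge0.
\]
Take the least $h<M$ with $X_{\ell_h}(\xi)-X_{\ell_{h+1}}(\xi)\le\alpha k$, and write $\ell=\ell_h$ and $n=\ell_{h+1}$. Every $n$-block $I$ makes a nonnegative contribution to this difference. If $E_I(\xi)\le\delta n$, its contribution is $X_{\ell,I}(\xi)$.

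At most $\alpha k$ $n$-blocks $I$ meet $F$. Call such a block \emph{heavy} if $I=[0,n)$, or if $I$ or one of its two neighbours has energy greater than $\delta n$. Otherwise call it \emph{light}. The heavy blocks have total length at most $n+3k/\delta$, so (a) holds for large $k$.

For a light block $I$, let $I^*$ be its union with its two neighbours, and put $e_I=\lceil E_{I^*}(\xi)\rceil$ and $x_I=\lceil X_{\ell,I^*}(\xi)\rceil$. Then
\[
\sum e_I\le4k,\qquad\sum x_I\le4\alpha k.
\]
Refine the class according to $h$, the set of heavy blocks, and the numbers $e_I,x_I$. The number of parts is at most
\[
M2^{\alpha k}\binom{5k}{\lfloor\alpha k\rfloor}^2=e^{O(\alpha\log(1/\alpha))k}.
\]

Let $B$ be one of the parts and let $I=[a,a+n)$ be light. Apply Lemma \ref{lma:sparse} to $\lambda^{n-a}A$, where $A\subset B$ realizes $b_B(I)$. We obtain
\[
\log b_B(I)\le Tx_I+\frac\alpha L\big(e_I+\#(F\cap I)\big).
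\]
Since $\#F\le\alpha kL$, the sum over the light blocks is at most $(4T+5)\alpha k$. Outside the heavy and light blocks, $[0,N_k)$ consists of at most $\alpha k+1$ intervals. These miss $F$, so $b_B\le1$ on each of them. Taking $\alpha$ small in terms of $\gamma$ completes the proof.
\end{proof}

\subsection{Fourier integrability and continuity}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
The inequality $u>|\cos\pi x|^p$ is strict, so $u\ge|\cos\pi x|^{p_0}$ for some $p_0\in(0,p)$. Then $w=\min\{u,1\}$ is a subcritical weight of length $1$, and $|\hat\mu|^{p_0}\le W_n$ for all $n$.

Let $\gamma>0$. By Proposition \ref{prop:mean} there is $n_*$ such that $\bar Z_n\le e^{\gamma n}$ for $n\ge n_*$. Apply Lemma \ref{lma:tree} to each set in Proposition \ref{prop:structure}, using $\bar Z$ on the heavy intervals and $b_B$ on the others. For large $k$,
\[
\int_{\Omega_k}|\hat\mu|^{p_0}\le e^{\gamma k}\,C^{\gamma k}\,e^{4\gamma k/\delta}\,e^{\gamma k}.
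\]
Neither $C$ nor $\delta$ depends on $\gamma$, so the integral is at most $e^{o(k)}$. Outside $\Omega_k$ we have $|\hat\mu|\le e^{-k}$. Summing over the sets $\Omega_{j+1}\setminus\Omega_j$ with $j\ge k$ gives
\begin{equation}\label{eq:tail}
\int_{\R\setminus\Omega_k}|\hat\mu|^p\ll e^{-(p-p_0)k/2}.
\end{equation}
As $\Omega_k$ is compact, the theorem follows.
\end{proof}

Lemma \ref{lma:tree} also applies to the weight $w=1$, for which $\bar Z_n\le2\lambda^n$. The same computation then bounds the Lebesgue measure of $\Omega_k$: for some $C_1=C_1(\lambda)$ and all large $k$,
\begin{equation}\label{eq:vol}
|\Omega_k|\le e^{C_1k}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
The polynomial $u_H$ of Lemma \ref{lma:major} has mean less than $1/\lambda$. Add a small positive constant to it, and apply \eqref{eq:lowdeg} and Theorem \ref{thm:crit} with $p=1$.
\end{proof}

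\subsection{Densities in $L^q$}
By the \emph{spectrum} of $g\in L^2(\R)$ lying in a set we mean that $\hat g$ vanishes almost everywhere outside that set. If the set is bounded, we take $g$ to be continuous.

\begin{lma}\label{lma:bessel}
Uniformly over $g\in L^2(\R)$ with spectrum in $\Omega_k$,
\[
\int|g|^2d\mu\le e^{o(k)}\|g\|_2^2.
\]
\end{lma}
\begin{proof}
Let $B$ be a Borel set. Let $\Gamma_j$ be the least constant such that $\int|g|^2d\mu\le\Gamma_j\|g\|_2^2$ whenever $g$ has spectrum in $B\cap I$ for some interval $I$ of length $\lambda^j$. Then $\Gamma_0\le1$. We claim that for $J=[j,j')$ of length $n$ and every $\epsilon>0$,
\begin{equation}\label{eq:Gamma}
\Gamma_{j'}\le\min\{2b_B(J),\,C_\epsilon\lambda^{\epsilon n}\}\,\Gamma_j.
\end{equation}
Write $g=\sum_sg_s$ by cutting the spectrum into cells of length $\lambda^j$. The $g_s$ are orthogonal in $L^2(\R)$, and at most $2b_B(J)$ of them are nonzero. So the first bound follows from the Cauchy--Schwarz inequality.

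For the second bound, put $h_s(y)=g_s(x+\lambda^{-j}y)$ and $h=\sum h_s$, where $x\in\R$. The spectra of the $h_s$ lie in consecutive unit intervals. Fix a Schwartz function $\psi$ with spectrum in $[-1,1]$ and $|\psi|\ge1$ on the support of $\mu$. The function $G=\psi h$ has spectrum in an interval of length $3\lambda^n$. Hence $|G|^2\ll|G|^2*|\varphi_n|$, where $\varphi_n(y)=\lambda^n\varphi(\lambda^ny)$ and $\varphi$ is an even Schwartz function with $\hat\varphi=1$ on $[-2,2]$. By \eqref{eq:frostman}, $|\varphi_n|*\mu\ll_\epsilon\lambda^{\epsilon n}$. The spectra of the $\psi h_s$ have bounded overlap, and $|\psi|^2\ll\omega*\mu$ with $\omega(t)=(1+t^2)^{-1}$. Therefore
\[
\int|h|^2d\mu\ll_\epsilon\lambda^{\epsilon n}\|G\|_2^2\ll\lambda^{\epsilon n}\sum_s\iint|h_s(y+t)|^2\,d\mu(y)\,\omega(t)\,dt.
\]
Average over $x$ with respect to the law of $\frac12\sum_{i<j}\pm\lambda^{-i}$. Then $x+\lambda^{-j}y$ has law $\mu$, so
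\[
\int|g|^2d\mu\ll_\epsilon\lambda^{\epsilon n}\sum_s\iint|g_s(z+\lambda^{-j}t)|^2\,d\mu(z)\,\omega(t)\,dt\ll\lambda^{\epsilon n}\Gamma_j\|g\|_2^2.
\]
In the last step we used that translating $g_s$ preserves its spectrum. This proves \eqref{eq:Gamma}.

Given $\gamma>0$, choose $\epsilon$ and $n_*$ with $C_\epsilon\lambda^{\epsilon n}\le e^{\gamma n}$ for $n\ge n_*$. For each set $B$ in Proposition \ref{prop:structure}, \eqref{eq:Gamma} gives $\Gamma_{N_k}\le2^{\gamma k}e^{\gamma k}e^{4\gamma k/\delta}$. Splitting the spectrum of $g$ among these sets costs a further factor $e^{\gamma k}$, by Cauchy--Schwarz. Since $\gamma$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
By \eqref{eq:lowdeg}, Theorem \ref{thm:crit} applies with $p=2$ and $u=\cos^2\pi x+\eta$. So $\mu$ has a density $f\in L^2$. Define $f_k$ by $\hat f_k=1_{\Omega_k}\hat\mu$. By \eqref{eq:tail} and \eqref{eq:vol}, there is $c>0$ such that for large $k$,
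\[
\|f-f_k\|_2\le e^{-ck},\qquad\|f_k\|_\infty\le e^{C_1k}.
\]
Fix integers $r\ge1$ and $K\ge\max\{4,2C_1/c\}$. For $1\le i\le r$, put
\[
k_i=K^ik,\qquad g_i=f_{k_1}f_{k_2}\cdots f_{k_i}.
\]
Then $\|g_i\|_\infty\le e^{2C_1k_i}\le e^{ck_{i+1}}$. By \eqref{eq:energy} and induction, $g_i$ has spectrum in $\Omega_{4k_i}$. Using Lemma \ref{lma:bessel} for both $g_i$ and $g_{i+1}$, we get
\begin{align*}
\|g_{i+1}\|_2^2&=\int g_i\overline{g_{i+1}}\,d\mu-\int(f-f_{k_{i+1}})\,g_i\overline{g_{i+1}}\,dx\\
&\le e^{o(k)}\|g_i\|_2\|g_{i+1}\|_2+\|g_{i+1}\|_2.
\end{align*}
Since $\|g_1\|_2\le\|f\|_2$ and $r$ is fixed, it follows that $\|g_r\|_2\le e^{o(k)}$.

If $f(x)>2e^{ck/r}$, then either $|f(x)-f_{k_i}(x)|\ge1$ for some $i\le r$, or $|g_r(x)|\ge e^{ck}$. By Chebyshev's inequality,
\[
|\{f>2e^{ck/r}\}|\le e^{-2ck+o(k)}.
\]
As $f$ has compact support, $f\in L^q$ for all $q<2r$. Finally, $r$ was arbitrary.
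\end{proof}

\subsection{Rational parameters}
\begin{proof}[Proof of Theorem \ref{thm:rat}]
Let $\lambda=a/b$ in lowest terms. If a nonzero integer polynomial vanishes at $\lambda$, its lowest nonzero coefficient is divisible by $a$. So $H(\lambda)=a\ge3$, and the first claim follows from Theorem \ref{thm:main}(i).

Now let $\lambda\le1.57$. From $\sin y\ge y-y^3/6$ we get
\[
a\sin\frac\pi{2a}>\frac\pi2-\frac{0.646}{a^2}.
\]
For $a\ge29$ the right side exceeds $1.57$. For $4\le a\le28$ we use $\lambda<11/7$, which gives
\[
\frac{11}7-\lambda\ge\frac1{7(a-1)}\ge\frac{0.85}{7(a-1)}+\frac{0.15}{189}>\frac{0.646}{a^2}+\Big(\frac{11}7-\frac\pi2\Big).
\]
So Theorem \ref{thm:main}(ii) applies whenever $a\ge4$.

This leaves $\lambda=3/2$, which lies exactly on the threshold $3\sin\frac\pi6$. Here we use $u_4$ and account for the relations. Write $u_4(x)=a_0+2\sum_{j=1}^3a_j\cos2\pi jx$, and put $c=\cos\frac\pi8$ and $s=\sin\frac\pi8$. Since $u_4$ is tangent to $\cos\pi x$ at $1/8$ and $3/8$,
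\[
a_0=\frac{c+s}2,\quad a_2=\frac{s-c}{16},\quad a_1-a_3=\frac{c-s}{2\sqrt2},\quad a_1+3a_3=\frac{c+s}{4\sqrt2}.
\]
Thus $u=u_4+0.001$ satisfies
\[
\hat u(0)<0.655,\quad|\hat u(\pm1)|<0.21,\quad|\hat u(\pm2)|<0.04,\quad|\hat u(\pm3)|<0.01.
\]
Suppose that $\sum_{j<n}q_j(3/2)^j=0$ with integers $|q_j|\le3$. By Gauss's lemma, $q_j=2r_{j-1}-3r_j$ for integers $r_j$ with $r_{-1}=r_{n-1}=0$. By induction $|r_j|\le1$. Hence $\M_n(u)\le(\mathbf A^n)_{00}$, where
\[
\mathbf A=\big(|\hat u(2r-3r')|\big)_{r,r'\in\{-1,0,1\}}\le
\begin{pmatrix}0.21&0.04&0\\0.01&0.655&0.01\\0&0.04&0.21\end{pmatrix}
\]
entrywise. The vector $v=(0.1,1,0.1)^{\mathsf T}$ satisfies $\mathbf Av\le0.66\,v$. So $\M_n(u)\le0.66^n\le(2/3)^n$, and Theorem \ref{thm:crit} gives $\hat\mu_{3/2}\in L^1$.
\end{proof}

\section{Questions}\label{sec:q}
Our continuity results use only $|\hat\mu_\lambda|$. For parameters with $H(\lambda)$ large, we expect $\pi/2$ to be the limit of this approach. Going further should require cancellation in the Fourier integral.

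\begin{ques}
Is $\mu_\lambda$ continuous for every algebraic $\lambda\in(1,2)$ without exact overlaps? Is the density of $\mu_{5/3}$ at least bounded?
\end{ques}

A compactly supported H\"older function has power Fourier decay. Our method avoids this property and does not prove it.

\begin{ques}
Is the density of $\mu_{3/2}$ H\"older continuous?
\end{ques}

\end{document}
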